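# The L²-Alexander torsion at its centre of symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dubois, Friedl and Lück proved that the $L^2$-Alexander torsion of a 3-manifold is symmetric about $t=1$. For closed hyperbolic manifolds we compute the symmetric representative to second order at that point:
$$\log\tau^{\rm sym}(e^s)=\frac{\operatorname{Vol}(N)}{6\pi}+\frac{\|\phi\|^2}{4\pi}s^2+o(s^2),$$
where $\|\phi\|$ is the harmonic norm. It follows that $\tau^{\rm sym}(t)=\tau^{\rm sym}(t')$ holds only for $t'=t^{\pm1}$. We also prove a convexity theorem valid for arbitrary coefficient groups.

## 1. Introduction

An *admissible triple* $(N,\phi,\gamma)$ consists of a compact, orientable, irreducible 3-manifold $N\neq S^1\times D^2$ with empty or toroidal boundary, a nonzero class $\phi\in H^1(N;\mathbb R)$, and a homomorphism $\gamma:\pi_1N\to G$ through which $\phi$ factors. Its $L^2$-Alexander torsion is a function $\tau:\mathbb R_{>0}\to\mathbb R_{\ge0}$, defined up to a power of $t$. It is called *full* if $\gamma=\mathrm{id}$.

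Dubois, Friedl and Lück [DFL1] proved that every representative satisfies
$$\tau(t^{-1})=t^n\tau(t)\tag{1.1}$$
for some $n$, and they determined the parity of $n$ for integral classes. Put
$$\tau^{\rm sym}(t)=t^{n/2}\tau(t),\qquad F(s)=\log\tau^{\rm sym}(e^s).$$
Then (1.1) says that $F$ is even.

### Previous results

- For the full torsion, $F(0)=\operatorname{Vol}(N)/6\pi$ (Lück–Schick [LS]).
- For the full torsion of a graph manifold, $F(s)=x_N(\phi)|s|/2$, where $x_N$ is the Thurston norm. For fibered classes the same holds when $|s|$ exceeds the entropy. Both results are in [DFL2], whose authors note that they have no information on the intermediate values.
- Liu [Li] proved that the full torsion is positive and continuous, and that $F(s)+m|s|$ is convex for large $m$. He proved the same for finitely generated residually finite $G$ in the weakly acyclic case.
- The degree of the full torsion is $x_N(\phi)$ [Li, FL]. Its leading coefficient is studied in [BFH, Du].
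- Lück [Lü2] developed twisting by finite-dimensional representations, including duality. Bénard and Raimbault [BR] proved analyticity near the holonomy representation. They use a spectral gap, which is absent at the trivial representation.

For hyperbolic $N$, these results do not decide whether $F$ has a corner at $0$, is constant near $0$, or does neither.

### New results

Let $\|\phi\|$ denote the $L^2$-norm of the harmonic 1-form representing $\phi$ in the hyperbolic metric (see [BD]).

**Theorem A.** *Let $N$ be a closed orientable hyperbolic 3-manifold and $0\ne\phi\in H^1(N;\mathbb R)$. The full $L^2$-Alexander torsion satisfies*
$$F(s)=\frac{\operatorname{Vol}(N)}{6\pi}+\frac{\|\phi\|^2}{4\pi}\,s^2+o(s^2)\qquad(s\to0).$$

The second theorem is much easier. It needs no hypothesis on $G$, and it removes Liu's term $m|s|$.

**Theorem B.** *For every admissible triple, either $\tau\equiv0$ or $\tau$ is positive and continuous. In the latter case, if $\gamma(\ker\phi)$ contains an element of infinite order, then $F$ is convex. In particular $\tau^{\rm sym}$ is then a nondecreasing function of $|\log t|$.*

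**Corollary C.** *Under the hypotheses of Theorem A:*

1. *$\tau^{\rm sym}(t)=\tau^{\rm sym}(t')$ if and only if $t'=t^{\pm1}$. Moreover $\tau^{\rm sym}(t)>e^{\operatorname{Vol}(N)/6\pi}$ for all $t\neq1$.*
2. *Every representative is differentiable at $1$, and the exponent in (1.1) is $n=-2\tau'(1)/\tau(1)$.*
3. *$\tau$ is not a monomial on any interval $(1,1+\varepsilon)$.*
4. *The full $L^2$-Alexander torsion determines the harmonic norm.*

Indeed, $F$ is even and convex by Theorem B, and it has a strict minimum at $0$ by Theorem A. So it is strictly increasing on $[0,\infty)$, which gives (1). The other parts are immediate from the expansion. The proof of Theorem A uses compactness, and we make no such claim for cusped manifolds.

### Method

We replace the torsion by the determinant of a differential operator (§3). We regularize this determinant at a scale $\eta$ that is a large multiple of $s^2$, and compute the result (§§4–5). The main difficulty is that Fuglede–Kadison determinants are only upper semicontinuous, so the singular values below $\eta$ must be controlled separately. We show that their density is asymptotically unchanged by the twist (§§6–7).

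Our use of rapid decay follows Haagerup's duality argument [H]. The identity in §6 is of Donnelly–Xavier type [DX]. The compactness argument in §7 was suggested by stability results for spectra on trees [ASW].

## 2. Determinants and the proof of Theorem B

We write $\operatorname{Tr}$ for the von Neumann trace on equivariant operators, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_1,\|\cdot\|_2$ for the norms defined by $\operatorname{Tr}$. *Trace class* means bounded with finite $\|\cdot\|_1$.

If $T-1$ is trace class, or if $T$ maps between Hilbert modules of the same finite dimension, put
$$\log\det T=\operatorname{Tr}\log|T|\in[-\infty,\infty).$$
Thus $\det T=0$ if $T$ has a kernel. This determinant is multiplicative and obeys the usual rule for block triangular matrices. Along holomorphic families $\log\det$ is subharmonic, and it is harmonic if the operators are invertible. See [Br] and [Lü1, §3.2].

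On cellular cochains of a cover, let $f$ act as multiplication by $\phi(g)$ on the $g$-translates of chosen lifts of the cells. The *twist* of an equivariant operator is
$$T_z=e^{-zf}Te^{zf}.$$
For imaginary $z$, twisting is a trace-preserving automorphism. Hence, when $T_z$ is holomorphic, $\det T_z$ depends only on $\operatorname{Re}z$. If $T_z$ is also invertible, then $\log\det T_z$ is an affine function of $\operatorname{Re}z$.

The twisted coboundaries $d_s$ are adjoint to the boundary maps defining $\tau(e^{\pm s})$. By (1.1), the logarithm of the torsion of $(C^*,d_s)$ is therefore $F(s)$ plus a linear function.

**Lemma 2.1.** *Let $C^0\to C^1\to C^2\to C^3$ be a complex of finite-dimensional Hilbert modules with Euler characteristic zero. Let $\delta:C^1\to C^0$ and $\delta:C^3\to C^2$ be morphisms with $\det(\delta d^0)>0$ and $\det(d^2\delta)>0$. Define $A:C^1\oplus C^3\to C^0\oplus C^2$ by*
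$$A(x_1,x_3)=(\delta x_1,\ dx_1+\delta x_3).\tag{2.1}$$
*Then $\det A=\tau^{(2)}(C)\det(\delta d^0)\det(d^2\delta)$. Here $\tau^{(2)}(C)=0$ unless $C$ is weakly acyclic and of determinant class.*

*Proof.* Let $I=\overline{\operatorname{im}d^0}$ and $Z=\ker d^2$. As a map $I\oplus I^\perp\oplus C^3\to C^0\oplus Z\oplus Z^\perp$, the operator $A$ is triangular. Its diagonal blocks map between modules of equal dimension. Their determinants are
$$\frac{\det(\delta d^0)}{\det(d^0:C^0\to I)},\qquad \det(d^1:I^\perp\to Z),\qquad\frac{\det(d^2\delta)}{\det(d^2:Z^\perp\to C^3)}.$$
The denominators are positive by multiplicativity. The middle term is positive exactly when $C$ is weakly acyclic and of determinant class. ∎

*Proof of Theorem B.* Use a handle decomposition with one 0-handle, and with one 3-handle if $N$ is closed and none otherwise. The entries of $d^0$ generate the augmentation ideal, as do those of $d^2$ in the closed case. So for any $g\in\pi_1N$ we can choose the maps $\delta$ over $\mathbb Z[\pi_1N]$ with $\delta d^0=1-g$ and, in the closed case, $d^2\delta=1-g$.

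Choose $g$ with $\gamma(g)$ of infinite order, which is possible since $\phi\ne0$. The twist of $1-g$ has determinant $\max(1,e^{\pm s\phi(g)})$. By Lemma 2.1, $F(s)$ is the sum of $\log\det A_s$ and a continuous function, which is linear if $\phi(g)=0$.

The function $\log\det A_z$ is subharmonic on $\mathbb C$ and depends only on $\operatorname{Re}z$. It is therefore identically $-\infty$, or finite and convex. ∎

## 3. Passing to a differential operator

From now on $N=\Gamma\backslash\mathbb H^3$ is closed, $\Gamma\subset\mathcal G=\mathrm{PSL}_2(\mathbb C)$, and $\gamma=\mathrm{id}$. By [LS] and Theorem B, $F$ is finite. Fix $o\in\mathbb H^3$, and let $r$ be the distance from $o$.

Let $\omega$ be the harmonic representative of $\phi$. Rescaling $\phi$ rescales $s$, so we may assume $|\omega|\le1$. On forms we twist using a harmonic function $f$ on $\mathbb H^3$ with $df=\omega$. A kernel $T(y,x)$ is then multiplied by $e^{z(f(x)-f(y))}$.

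By cocompactness, elliptic estimates for equivariant operators are uniform on $\mathbb H^3$. Bounded equivariant maps $L^2\to H^4$ are trace class, and
$$\|T\|_2^2=\int_N\int_{\mathbb H^3}|T(y,x)|^2\,dy\,dx .$$

On $L^2(\mathbb H^3;\Lambda^0\oplus\Lambda^1)$ consider the self-adjoint elliptic operators
$$B(h,\alpha)=(d^*\alpha,\ dh+*d\alpha),\qquad L=p(B),\qquad p(\lambda)=\lambda(1+\lambda^2)^2.$$
We have $B^2=\Delta$. The factor $(1+\lambda^2)^2$ makes the resolvents of $L$ trace class. For real $s$, the operator $L_s$ is elliptic with real coefficients, $L_s^*=L_{-s}$, and $L_s-L:H^4\to L^2$ has norm $O(|s|)$. Put $\Psi=L(L-i)^{-1}$.

**Proposition 3.1.** *Near $s=0$, the function $\log\det\Psi_s-F(s)$ is affine. In particular $L_s$ is injective for small $s$.*

*Proof.* We work with the spaces $H^\infty=\bigcap_m H^m$ of forms and with spaces of $\ell^2$-cochains. On the latter, all Sobolev norms are declared equal. Call an equivariant operator $T$ *analytic* if for every $m$ there is an $m'$ such that $T_z$ extends holomorphically from the imaginary axis to a neighbourhood of $0$, as a bounded map $H^{m'}\to H^m$.

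Sums and composites of analytic operators are analytic. So are equivariant $C^\infty$-continuous operators of finite propagation, and inverses of invertible equivariant elliptic differential operators.

Apply Weil's proof of de Rham's theorem [BT, §§8–9] to the lift of a finite cover of $N$ by small convex balls. Its chain maps and homotopies are built from restrictions, a partition of unity and Poincaré homotopies, so they are analytic. Compose with a cellular homotopy equivalence between the nerve and a triangulation of $N$. This gives an analytic homotopy equivalence between the $H^\infty$ de Rham complex and the $\ell^2$-cochain complex of the triangulation.

In both complexes take $\delta=d^*$. The Laplacians in degrees $0$ and $3$ have analytic inverses. On forms this holds because they are $\ge1$, and on cochains because $\Gamma$ is nonamenable. Each complex is therefore the direct sum of a contractible complex and
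$$d:\ker(\delta|_{\deg1})\to\ker(d|_{\deg 2}),$$
with analytic projections and contraction. The same is true of the corresponding two-term complex (2.1).

For forms, (2.1) is $B$ up to Hodge stars and signs, and $\Psi$ is $B$ times an analytic isomorphism. So the cellular two-term complex $A:\mathcal C\to\mathcal C$ is analytically homotopy equivalent to $\Psi:\mathcal W\to\mathcal W$. Here $\mathcal C$ is a finite sum of copies of $\ell^2\Gamma$, and $\mathcal W=H^\infty(\Lambda^0\oplus\Lambda^1)$. By Lemma 2.1, $\log\det A_s-F(s)$ is affine near $0$.

Let $(u_1,u_2)$ be the equivalence, so that $u_2A=\Psi u_1$. Its cone $\mathcal C\to\mathcal C\oplus\mathcal W\to\mathcal W$ is split exact. A retraction $(w_1,w_2)$ of the first map gives an analytic isomorphism $Q$ with
$$Q=\begin{pmatrix}w_1&w_2\\-u_2&\Psi\end{pmatrix},\qquad Q\begin{pmatrix}A&0\\u_1&1\end{pmatrix}=\begin{pmatrix}1&w_2\\0&\Psi\end{pmatrix}.\tag{3.1}$$

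The operator $T=1-\Psi$ gains five derivatives. Subtracting $w_2\sum_{j<m}T^j$ times the second row from the first replaces $w_2$ by $w_2T^m$. We may therefore assume that $w_2$ is analytic on $L^2$. Then $Z=1-Q$ gains five derivatives, and $Z_z$ is a holomorphic trace class family. Also $Q^{-1}=\sum_{j<m}Z^j+Q^{-1}Z^m$ is bounded on $L^2$, as one sees by taking $m$ large.

Thus $\log\det Q_z$ is harmonic near $0$. By (3.1) it equals $\log\det\Psi_z-\log\det A_z$, which depends only on $\operatorname{Re}z$. So it is affine. ∎

## 4. Resolvent estimates

### Rapid decay

By [J], there are $C,q\ge1$ with the following property. If $u\in\mathbb C\Gamma$ is supported on elements moving $o$ by at most $\rho$, then $\|u\|\le C(1+\rho)^q\|u\|_2$. Let $T^{\le\rho}$ denote the operator whose kernel is that of $T$ restricted to $d(x,y)\le\rho$.

**Lemma 4.1.** *We have $\|T^{\le\rho}\|\le C(1+\rho)^q\|T^{\le\rho}\|_2$. If $T$ is trace class, then $\|T^{\le\rho}\|_2\le C(1+\rho)^q\|T\|_1$.*

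*Proof.* Using an orthonormal basis of sections over a bounded fundamental domain, write $T^{\le\rho}$ as a matrix $(u_{ij})$ over $\mathbb C\Gamma$. Then $\|T^{\le\rho}\|^2\le\sum\|u_{ij}\|^2$, which gives the first inequality. The second follows from
$$\|T^{\le\rho}\|_2^2=\operatorname{Tr}\big(T(T^{\le\rho})^*\big)\le\|T\|_1\|T^{\le\rho}\|.\qquad∎$$

Write $X_j\rightsquigarrow Z$ if the kernels of $X_j$ converge to $Z$ as distributions and $\|X_j^{\le\rho}\|_2\le C(1+\rho)^q$ uniformly in $j$ and $\rho$. For every smooth compactly supported section $v$ (a *test section*), this implies
$$\|X_jv\|_{L^2(r\le\rho)}+\|X_j^*v\|_{L^2(r\le\rho)}\le C_v(1+\rho)^{2q}.\tag{4.1}$$

### The untwisted resolvent

On functions and exact 1-forms, $B^2\ge1$. On coclosed 1-forms, the Plancherel theorem [CH] says that $g(B)$ has kernel $\int_{\mathbb R}g(\lambda)k_\lambda\,d\lambda$. Here $k_\lambda$ is $\mathcal G$-invariant, $Bk_\lambda=\lambda k_\lambda$, and $\operatorname{tr}k_\lambda(o,o)=(1+\lambda^2)/2\pi^2$.

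Let $e_1,e_2,e_3$ be an orthonormal basis of $T_o^*\mathbb H^3$. Let $Y_j$ be the corresponding coordinate functions on the unit sphere, and $\star$ the Hodge star of that sphere. Then
$$4\pi^2k_\lambda(\cdot,o)e_j=\frac{2h_\lambda}{\sinh^2r}Y_j\,dr+h_\lambda'\,dY_j-\lambda h_\lambda\star dY_j,\qquad h_\lambda=\coth r\,\frac{\sin\lambda r}{\lambda}-\cos\lambda r.\tag{4.2}$$

To check this, note that rotational symmetry forces the shape $aY_j\,dr+b\,dY_j+c\star dY_j$. The eigenvalue equation reads
$$\lambda a=-2c/\sinh^2r,\qquad\lambda b=-c',\qquad\lambda c=b'-a.$$
With $c=-\lambda h$ it becomes $h''=(2/\sinh^2r-\lambda^2)h$. The regular solution is $h_\lambda\sim(1+\lambda^2)r^2/3$, and the trace at $o$ fixes the constant.

Put
$$V=h_0=r\coth r-1,\qquad K=\pi k_0,\qquad \nu_0=\int_N\operatorname{tr}K(x,x)\,dx=\frac{\operatorname{Vol}(N)}{2\pi}.$$
Then $4\pi K(\cdot,o)e_j=d(V'Y_j)$, and $V'\to1$ at infinity. We shall use the following uniqueness statement.

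**(U)** *A triple of closed and coclosed 1-forms that transforms under $\mathrm{SO}(3)$ like $(e_j)$ is a scalar multiple of $(d(V'Y_j))$.*

Indeed, their primitives vanishing at $o$ are harmonic functions of the form $u(r)Y_j$, and the regular solution $u$ is unique up to scale.

For small $\eta>0$ let $R=R(\eta)=(L-i\eta)^{-1}$. Let $m_\eta(r)$ be the integral of $|R(\cdot,o)|^2$ over the sphere of radius $r$.

**Lemma 4.2.** *As $\eta\to0$, we have $\eta\|R\|_2^2\to\nu_0$. The kernel of $R$ converges in $L^2_{\rm loc}$ to $P+iK$, where $P$ is real and symmetric. For $r\geq 1$,*
$$m_\eta(r)^{1/2}=\big(\pi^{-1/2}+O(\eta)\big)e^{-\eta'r}+O(e^{-r/2}),\tag{4.3}$$
*where $\eta'(1-\eta'^2)^2=\eta$ and $\eta\le\eta'=\eta+O(\eta^3)$.*

*Proof.* Let $g=(p-i\eta)^{-1}$. Let $\chi\in C_c^\infty(-1,1)$ equal $1$ near $0$. Then $(1-\chi(B))R$ converges in $\|\cdot\|_2$, while $\chi(B)R$ has kernel $\int\chi gk_\lambda\,d\lambda$. Since $p'(0)=1$, we have $g\to\mathrm{p.v.}(1/p)+i\pi\delta_0$. This proves the first two assertions.

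We turn to (4.3). On functions and exact forms,
$$R=(L+i\eta)\big(j(\Delta_0)\oplus d\,j(\Delta_0)\Delta_0^{-1}d^*\big),\qquad j(\mu)=\big(\mu(1+\mu)^4+\eta^2\big)^{-1}.$$
The poles of $j(\mu)$ and $j(\mu)/\mu$ lie near $0$ and $-1$. Apply Cauchy's formula on a fixed contour around them in $\operatorname{Re}\mu\le3/4$. The kernel of $(\Delta_0-\mu)^{-1}$ is $e^{-r\sqrt{1-\mu}}/(4\pi\sinh r)$. So this part of the kernel of $R$ is $O(e^{-3r/2})$, and it contributes $O(e^{-r/2})$ to (4.3).

On coclosed forms use (4.2). We have
$$h_\lambda'\pm i\lambda h_\lambda=(\coth r\mp i\lambda)e^{\pm i\lambda r}-\frac{\sin\lambda r}{\lambda\sinh^2r}.$$
The only pole of $g$ in $|\operatorname{Im}\lambda|\le1/2$ is $i\eta'$. Shifting the contour to $\operatorname{Im}\lambda=\pm1/2$ shows that the Fourier transform of $g$ is uniformly bounded. Hence $\int g\,\lambda^{-1}\sin\lambda r\,d\lambda$ and $\int gh_\lambda\,d\lambda$ are $O(r)$, and the radial component contributes $O(re^{-r})$.

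For $I_\pm=\int g\,(h_\lambda'\pm i\lambda h_\lambda)\,d\lambda$, the same shifts give
$$I_+=(2\pi i+O(\eta))e^{-\eta'r}+O(e^{-r/2}),\qquad I_-=O(e^{-r/2}).$$
Since $\sum_j\int_{S^2}|dY_j|^2=8\pi$, the tangential component has squared norm $(|I_+|^2+|I_-|^2)/4\pi^3$. This gives (4.3). ∎

### Twisting the resolvent

**Lemma 4.3.** *For small $\eta$ and $|z|^2<\eta/2$, the twist $R_z$ is a holomorphic trace class family and equals $(L_z-i\eta)^{-1}$. It satisfies*
$$\|R_z\|_2^2\le C/\eta,\qquad\|R_z^{\le\rho}\|_2^2\le C(1+\rho).$$
*Moreover,*
$$\sigma(\eta):=\eta^2\|[R,f]\|_2^2\longrightarrow\frac{\|\phi\|^2}{4\pi}\qquad(\eta\to0).\tag{4.4}$$

*Proof.* Let $\mathcal D=\partial_r^2+2\coth r\,\partial_r$. For real $t$, let $M(r)$ be the mean of $e^{t(f-f(x))}$ over the sphere of radius $r$ about $x$. Since $f$ is harmonic and $|df|\le1$, we have $0\le\mathcal DM\le t^2M$. So $w=M'/M$ satisfies $w\ge0$, $w(0)=0$ and $w'+2w\le t^2$. Hence $M(r)\le e^{t^2r/2}$.

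The norm $|R(y,x)|$ depends only on $d(x,y)$. Therefore the part of $R_z$ with $l\le d(x,y)<l+1$ has squared 2-norm at most
$$\operatorname{Vol}(N)\int_l^{l+1}e^{\eta r}m_\eta(r)\,dr\le Ce^{-\eta l}.$$
This gives both bounds. By Lemma 4.1 the sum of these parts also converges in operator norm, so $R_z$ is bounded and holomorphic.

The resolvent identities between $R$ and $(L-i)^{-1}$ persist under twisting, by analytic continuation. They show that $R_z$ is holomorphic in trace norm and inverts $L_z-i\eta$.

Finally, let $W(r)$ be the spherical mean of $(f-f(x))^2$ about $x$, integrated over $x\in N$. Then $\mathcal DW=2\|\phi\|^2$ and $W(0)=W'(0)=0$. Since $\mathcal DV=2$, we get $W=\|\phi\|^2V$. By (4.3),
$$\|[R,f]\|_2^2=\|\phi\|^2\int_0^\infty Vm_\eta\,dr\sim\frac{\|\phi\|^2}{\pi}\int_0^\infty re^{-2\eta r}dr=\frac{\|\phi\|^2}{4\pi\eta^2}.\qquad∎$$

## 5. The regularized determinant

For small real $s$ define
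$$a(s,\eta)=\eta(L_s^*L_s+\eta^2)^{-1},\qquad\nu(s,\eta)=\operatorname{Tr}a(s,\eta).$$
By Lemma 4.2, $\nu(0,\eta)\to\nu_0$. Both $L_s$ and $L_s^*=L_{-s}$ are injective, so polar decomposition gives
$$\nu(s,\eta)=\nu(-s,\eta).\tag{5.1}$$

**Proposition 5.1.** *If $\eta$ and $\varepsilon=|s|/\sqrt\eta$ are sufficiently small, then*
$$F(s)-F(0)=\big(\sigma(\eta)+O(\sqrt\varepsilon)\big)s^2-\int_0^\eta\big(\nu(s,u)-\nu(0,u)\big)\,du.$$
*The implied constant is independent of $s$ and $\eta$.*

*Proof.* Let $U=1+2i\eta R$, which is unitary. Put $W=(U_s^*U_s-1)/2$.

The operator $J=(L_s^*L_s+\eta^2)^{1/2}R_s$ is bounded and invertible. From $L_sR_s=(1+U_s)/2$ we obtain
$$J^*J=1+W,\qquad|L_sR_s|^2=J^*(1-\eta a)J.$$
Using the polar decomposition of $J$, it follows that
$$\log\det(L_sR_s)=\tfrac12\operatorname{Tr}\log(1+W)-\int_0^\eta\nu(s,u)\,du.\tag{5.2}$$

Next, $L_zR_z=\Psi_z\,(1+i(\eta-1)R_z)$, and the last factor is invertible for $|z|^2<\eta/2$. By Proposition 3.1, the left side of (5.2) is $F(s)$ plus an affine function. Average (5.2) over $\pm s$ and subtract its value at $0$. By (1.1) and (5.1), it remains to prove that
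$$\operatorname{Tr}\log(1+W)=\tfrac12s^2\|U'\|_2^2+O(s^2\sqrt\varepsilon),\tag{5.3}$$
where $U'=[U,f]$ and $\|U'\|_2^2=4\sigma(\eta)$.

Lemma 4.3 gives $\|U_z-1\|_2\le C\sqrt\eta$. By Cauchy's estimates,
$$\|U_z-U-zU'\|_2\le C|z|^2/\sqrt\eta\qquad(|z|\le\sqrt\eta/2).\tag{5.4}$$

*The trace of $W$.* We have $2\operatorname{Tr}W=\|U_s-1\|_2^2+2\operatorname{Re}\operatorname{Tr}(U_s-1)$, and this vanishes at $s=0$. The holomorphic function $\operatorname{Tr}(U_z-1)$ is constant, because it is constant on the imaginary axis.

The function $\operatorname{Tr}\big((U-1)^*(U_z-1)\big)$ is holomorphic and bounded by $C\eta$. Its expression in terms of kernels shows that it is even, has second derivative $\|U'\|_2^2$ at $0$, and equals $\|U_s-1\|_2^2$ at $z=2s$. Hence
$$\operatorname{Tr}W=s^2\|U'\|_2^2+O(s^2\varepsilon^2).\tag{5.5}$$

*The remainder.* Let $\kappa(t)=(w-\log(1+w))^{1/2}$, where $w=(t^2-1)/2$. This is an even Lipschitz function on $\mathbb R$, and
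$$\operatorname{Tr}(W-\log(1+W))=\|\kappa(|U_s|)\|_2^2.$$
Lipschitz functions of self-adjoint operators are Lipschitz in $\|\cdot\|_2$. Applied to $\left(\begin{smallmatrix}0&T^*\\T&0\end{smallmatrix}\right)$, this gives $\|\kappa(|T|)-\kappa(|T'|)\|_2\le C\|T-T'\|_2$.

Put $\theta=\sqrt{\varepsilon\eta}$ and $\tilde U=U+\frac{s}{i\theta}(U_{i\theta}-U)$. Since $U_{i\theta}$ is unitary, $\|\tilde U-U\|\le2\sqrt\varepsilon$. By (5.4), both $\tilde U-U-sU'$ and $\tilde U-U_s$ have 2-norm $O(|s|\sqrt\varepsilon)$.

The operator $U^*U'$ is self-adjoint. So $\tilde W=(\tilde U^*\tilde U-1)/2$ satisfies
$$\|\tilde W\|=O(\sqrt\varepsilon),\qquad\|\tilde W-sU^*U'\|_2=O(|s|\sqrt\varepsilon).$$
Taylor's formula for the logarithm now gives
$$\|\kappa(|\tilde U|)\|_2^2=\tfrac12s^2\|U'\|_2^2+O(s^2\sqrt\varepsilon).$$
By the Lipschitz bound, the same holds with $U_s$ in place of $\tilde U$. Subtracting this from (5.5) proves (5.3). ∎

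## 6. Equidistribution at zero energy

Let $E_\varepsilon$ be the spectral projection of $B$ for $[-\varepsilon,\varepsilon]$. For $\varepsilon<1$, its range consists of coclosed 1-forms. Call a sequence of trace class operators $X_j$ *concentrated* if $\sup_j\|X_j\|_1<\infty$ and, for every $\varepsilon>0$,
$$\|(1-E_\varepsilon)X_j\|_1+\|X_j(1-E_\varepsilon)\|_1\to0.$$

**Proposition 6.1.** *If $(X_j)$ is concentrated and $\operatorname{Tr}X_j\to t$, then $X_j\rightsquigarrow(t/\nu_0)K$.*

*Proof. Step 1: forms of small energy are almost constant along horospheres.* Use the upper half-space model $(x,y)\in\mathbb R^2\times\mathbb R_{>0}$, with $o=(0,1)$. Write a compactly supported 1-form as $\psi=\alpha+h\,dy$, with $\alpha$ horizontal. With Euclidean norms and derivatives under the integral sign, integration by parts gives
$$\begin{aligned}\|B\psi\|^2&=\int y\big(|\operatorname{curl}\alpha|^2+|\partial_y\alpha-\nabla_xh|^2+|\operatorname{div}\alpha+\partial_yh-h/y|^2\big)\,dx\,dy\\&=\int\big(y|\nabla\alpha|^2+y|\nabla h|^2+|h|^2/y-4\operatorname{Re}(\bar h\operatorname{div}\alpha)\big)\,dx\,dy.\end{aligned}$$
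Also
$$\operatorname{Re}\int\bar h\operatorname{div}\alpha=\operatorname{Re}\int(\partial_y\alpha-\nabla_xh)\cdot\bar\alpha\le\|B\psi\|\|\psi\|.$$
By density, every unit vector $\psi$ in the range of $E_\varepsilon$ therefore satisfies
$$\|y\,\partial_{x_i}\psi\|^2\le\varepsilon^2+4\varepsilon\qquad(i=1,2).\tag{6.1}$$

*Step 2: such forms equidistribute.* Let $v$ be a test 1-form. Let $\zeta$ be a real continuous function on $\Gamma\backslash\mathcal G$ with mean zero. Define a bounded self-adjoint $\Gamma$-equivariant operator $O$ by
$$\langle O\psi,\psi\rangle=\int_{\mathcal G}\zeta(g)\,|\langle\psi,gv\rangle|^2\,dg.$$
We claim that $\|E_\varepsilon OE_\varepsilon\|\to0$ as $\varepsilon\to0$.

Let $\psi_j$ be unit vectors in the range of $E_{\varepsilon_j}$, where $\varepsilon_j\to0$. Write $g=b_{x,y}k$, with $k\in\mathrm{SO}(3)$ and $b_{x,y}(x',y')=(x+yx',yy')$. Then $dg=y^{-3}dx\,dy\,dk$. Fix $k$, and put $\Phi_j(x,y)=\langle\psi_j,b_{x,y}kv\rangle$.

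For any test section $v'$, the map $\psi\mapsto\langle\psi,b_{x,y}v'\rangle$ is bounded into $L^2(y^{-3}dx\,dy)$, by Cauchy–Schwarz and Fubini. Thus $\|\Phi_j\|$ is bounded uniformly in $j$ and $k$. Moreover, writing $y'$ for the height function,
$$y\,\partial_{x_i}\Phi_j=\big\langle y'\partial_{x_i}\psi_j,\ b_{x,y}\big((kv)/y'\big)\big\rangle.$$
This tends to zero in $L^2$ by (6.1). Hence $\Phi_j(x+y\xi,y)-\Phi_j(x,y)\to0$ in $L^2$ for each $\xi\in\mathbb R^2$.

Push $|\Phi_j|^2y^{-3}dx\,dy$ forward to $\Gamma\backslash\mathcal G$ by $(x,y)\mapsto\Gamma b_{x,y}$. Since $b_{x,y}b_{\xi,1}=b_{x+y\xi,y}$, every weak limit of these measures is invariant under the horospherical group $\{b_{\xi,1}\}$. This group acts uniquely ergodically on the compact space $\Gamma\backslash\mathcal G$ [V]. So every weak limit is a multiple of Haar measure, and the integrals of $\zeta(\,\cdot\,k)$ tend to zero. Dominated convergence in $k$ proves the claim.

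*Step 3: identification of the limit.* The growth bound required for $\rightsquigarrow$ follows from Lemma 4.1. For the convergence, it suffices to show that each subsequence has a further subsequence with the stated limit.

Choosing $\varepsilon_j\to0$ slowly, we may replace $X_j$ by $E_{\varepsilon_j}X_jE_{\varepsilon_j}$. Splitting into four positive parts, we may assume $X_j\ge0$.

For all $l,m$, the operators $B^lX_jB^m$ are bounded in trace norm. By Lemma 4.1 and ellipticity, a subsequence of the kernels converges in $C^\infty_{\rm loc}$. The limit $Z$ is a kernel on 1-forms with $BZ=0$ and $\int_N\operatorname{tr}Z(x,x)\,dx=t$. By Step 2,
$$\int_{\Gamma\backslash\mathcal G}\zeta(g)\langle Zgv,gv\rangle\,dg=\lim_j\operatorname{Tr}(X_jO)=0.$$
So $\langle Zgv,gv\rangle$ is independent of $g$. By polarization, $Z$ is $\mathcal G$-invariant. By (U) it is a multiple of $K$, and its trace determines the multiple. ∎

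## 7. Stability of the small singular values

**Proposition 7.1.**

(a) *The function $\nu(s,\eta)$ is bounded for $(s,\eta)$ near $(0,0)$ with $\eta>0$.*

(b) *For each $u>0$, we have $\nu(s,us^2)\to\nu_0$ as $s\to0$.*

*Proof.* Put $a=a(s,\eta)$, $b=a(-s,\eta)$ and $S=L_s^*(L_sL_s^*+\eta^2)^{-1}$. Then
$$H=\begin{pmatrix}0&L_{-s}\\L_s&0\end{pmatrix}\quad\text{has resolvent}\quad\mathcal R=(H-i\eta)^{-1}=\begin{pmatrix}ia&S\\S^*&ib\end{pmatrix}.$$
All limits below are along sequences $(s,\eta)\to(0,0)$. We begin with three observations.

*Concentration.* Fix $\varepsilon>0$ and let $Q_\varepsilon=(1-E_\varepsilon)L^{-1}$, a bounded map $L^2\to H^5$. For $|\mu|\le|s|$, write
$$1-E_\varepsilon=Q_\varepsilon(L_s-\mu)-Q_\varepsilon(L_s-L-\mu).$$
This gives
$$\|(1-E_\varepsilon)X\|_2\le C_\varepsilon\big(\|(L_s-\mu)X\|+|s|\,\|X\|_2\big).\tag{7.1}$$
Taking $X=a^{1/2}$ and $\mu=0$ yields
$$\|(1-E_\varepsilon)a\|_1\le C_\varepsilon(\sqrt\eta+|s|\sqrt\nu)\sqrt\nu.$$
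So $a/\max(1,\nu)$ is concentrated. By (5.1), the same holds for $b$.

*Products pass to the limit.* Let $\vartheta$ be the third Euclidean coordinate in the Poincaré ball centred at $o$. All its covariant derivatives of positive order are $O(e^{-r})$. Thus $c_s=[L_s,\vartheta]$ is a differential operator whose coefficients are $O(e^{-r})$, uniformly for small $s$. Put $c=c_0$. We read $X'cX$ as the form $\langle cXv,X'^*v'\rangle$ on test sections.

Let $X$ and $X'$ be among $a,b,S,S^*$, possibly divided by numbers $\ge1$. Suppose that $X\rightsquigarrow Z$ and $X'\rightsquigarrow Z'$. Then
$$X'c_{\pm s}X\to Z'cZ.\tag{7.2}$$
Indeed, for one choice of sign, $(L_{\mp s}L_{\pm s}+\eta^2)Xv$ has fixed compact support and is bounded in $C^\infty$. Interior elliptic estimates extend (4.1) to all derivatives of $Xv$. So $Xv$ converges in $C^\infty_{\rm loc}$, while $X'^*v'$ converges weakly in $L^2_{\rm loc}$. The factor $e^{-r}$ makes the tails of the integrals uniformly small, and (7.2) follows.

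*The form $KcK$ is nonzero.* Let $v_j=\beta(r)\,d(rY_j)$, where $\beta\ge0$ is a bump function supported close to $o$. Since $K(o,o)$ is a positive scalar on 1-forms, $Kv_j(o)\neq0$. By (U), after scaling $\beta$ we have $Kv_j=du_j$, where $u_j=V'Y_j$.

Expand $c=[p(B),\vartheta]$ into terms $B^l[B,\vartheta]B^m$. The forms $du_j$ are killed by $B$, and they are $O(e^{-r})$ together with their derivatives. So integration by parts removes every term except the one with $l=m=0$. By Stokes' theorem,
$$\langle cKv_1,Kv_2\rangle=\int_{\mathbb H^3}d\vartheta\wedge du_1\wedge du_2=\int_{S^2}Y_3\,dY_1\wedge dY_2=\pm\frac{4\pi}3\neq0.\tag{7.3}$$

*Proof of (a).* Suppose that $\nu\to\infty$ along a sequence. By Proposition 6.1, both $a/\nu\rightsquigarrow K/\nu_0$ and $b/\nu\rightsquigarrow K/\nu_0$.

For a test section $v$ we have $\langle av,v\rangle\le C_v\nu$. Since $a^2\le a/\eta$ and $aL_s^*L_sa\le\eta a$, it follows that
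$$\|av\|^2\le C_v\nu/\eta,\qquad\|L_sav\|^2\le C_v\nu\eta.$$
The same bounds hold for $b$ and $L_{-s}$. Since $\vartheta$ is bounded,
$$\langle c_{-s}bv,av'\rangle=\langle\vartheta bv,L_sav'\rangle-\langle\vartheta L_{-s}bv,av'\rangle=O(\nu).$$
Dividing by $\nu^2$ and applying (7.2) gives $KcK=0$. This contradicts (7.3).

*Proof of (b).* Let $\eta=us^2$. By (a), we may pass to a subsequence along which $\nu\to\alpha\nu_0$ with $\alpha\ge0$. We must show that $\alpha=1$. Proposition 6.1 gives $a\rightsquigarrow\alpha K$ and $b\rightsquigarrow\alpha K$.

To find the limit of $S$, put $\tilde R=(L_s-4is^2)^{-1}$. By Lemmas 4.2 and 4.3, this inverse exists, $\|\tilde R\|_2=O(1/|s|)$, and $\tilde R\rightsquigarrow P+iK$. From $SL_s=1-\eta a$ we obtain
$$S-\tilde R=-(\eta a+4is^2S)\tilde R.$$
We also have $\|a\|_2^2+\|S\|_2^2=\nu/\eta=O(s^{-2})$. So $S-\tilde R$ is bounded in trace norm.

By (7.1), the operators $(1-E_\varepsilon)a$, $(1-E_\varepsilon)S$ and $(1-E_\varepsilon)\tilde R^*$ are bounded in 2-norm. For the last one we use $(L_{-s}+4is^2)\tilde R^*=1$. Hence $S-\tilde R$ is concentrated.

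By Proposition 6.1, along a further subsequence we have $S\rightsquigarrow P+tK$ for some $t\in\mathbb C$. The kernels $S$, $P$ and $K$ are real, so $t$ is real. Consequently $S^*$ has the same limit.

The identity $[\vartheta,\mathcal R]=\mathcal R[H,\vartheta]\mathcal R$ has the components
$$[\vartheta,a]=ac_{-s}S^*+Sc_sa,\qquad[\vartheta,S]=Sc_sS-ac_{-s}b.$$
By (7.2), their limits are
$$\begin{aligned}\alpha[\vartheta,K]&=\alpha(KcP+PcK)+2\alpha t\,KcK,\\ [\vartheta,P]+t[\vartheta,K]&=PcP+t(KcP+PcK)+(t^2-\alpha^2)KcK.\end{aligned}$$
The same identities with $s=0$ and $\eta\to0$, where $a=b\rightsquigarrow K$ and $S\rightsquigarrow P$, give
$$[\vartheta,K]=KcP+PcK,\qquad[\vartheta,P]=PcP-KcK.$$
Subtracting and using (7.3), we find that $\alpha t=0$ and $\alpha^2=1+t^2$. Since $t$ is real, this forces $t=0$ and $\alpha=1$. ∎

## 8. Proof of Theorem A

Fix a large $\Lambda$, and apply Proposition 5.1 with $\eta=\Lambda s^2$. The integral there equals
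$$s^2\int_0^\Lambda\big(\nu(s,us^2)-\nu(0,us^2)\big)\,du.$$
By Proposition 7.1 and Lemma 4.2, the integrand is uniformly bounded and tends to zero pointwise. So this term is $o(s^2)$. Together with (4.4), this gives
$$\limsup_{s\to0}\left|\frac{F(s)-F(0)}{s^2}-\frac{\|\phi\|^2}{4\pi}\right|\le C\Lambda^{-1/4},$$
with $C$ independent of $\Lambda$. Letting $\Lambda\to\infty$ and using $F(0)=\operatorname{Vol}(N)/6\pi$ completes the proof. ∎

## References

[ASW] M. Aizenman, R. Sims, S. Warzel, *Stability of the absolutely continuous spectrum of random Schrödinger operators on tree graphs*, Probab. Theory Related Fields 136 (2006).

[BFH] F. Ben Aribi, S. Friedl, G. Herrmann, *The leading coefficient of the $L^2$-Alexander torsion*, arXiv:1806.10965.

[BR] L. Bénard, J. Raimbault, *Twisted $L^2$-torsion on the character variety*, arXiv:2009.06581.

[BT] R. Bott, L. Tu, *Differential Forms in Algebraic Topology*, Springer, 1982.

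[BD] J. Brock, N. Dunfield, *Norms on the cohomology of hyperbolic 3-manifolds*, arXiv:1510.06292.

[Br] L. G. Brown, *Lidskii's theorem in the type II case*, in Geometric Methods in Operator Algebras (Kyoto, 1983), Pitman Res. Notes Math. 123, 1986.

[CH] R. Camporesi, A. Higuchi, *The Plancherel measure for $p$-forms in real hyperbolic spaces*, J. Geom. Phys. 15 (1994).

[DX] H. Donnelly, F. Xavier, *On the differential form spectrum of negatively curved Riemannian manifolds*, Amer. J. Math. 106 (1984).

[Du] J. Duan, *Guts determine the leading coefficients of $L^2$-Alexander torsions*, arXiv:2311.04115.

[DFL1] J. Dubois, S. Friedl, W. Lück, *The $L^2$-Alexander torsion is symmetric*, arXiv:1411.2292.

[DFL2] J. Dubois, S. Friedl, W. Lück, *The $L^2$-Alexander torsion of 3-manifolds*, arXiv:1410.6918.

[FL] S. Friedl, W. Lück, *The $L^2$-torsion function and the Thurston norm of 3-manifolds*, arXiv:1510.00264.

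[H] U. Haagerup, *An example of a non nuclear $C^{\ast}$-algebra, which has the metric approximation property*, Invent. Math. 50 (1979).

[J] P. Jolissaint, *Rapidly decreasing functions in reduced $C^{\ast}$-algebras of groups*, Trans. Amer. Math. Soc. 317 (1990).

[Li] Y. Liu, *Degree of $L^2$-Alexander torsion for 3-manifolds*, Invent. Math. 207 (2017), arXiv:1509.08866.

[Lü1] W. Lück, *$L^2$-Invariants: Theory and Applications to Geometry and K-Theory*, Springer, 2002.

[Lü2] W. Lück, *Twisting $L^2$-invariants with finite-dimensional representations*, arXiv:1510.00057.

[LS] W. Lück, T. Schick, *$L^2$-torsion of hyperbolic manifolds of finite volume*, Geom. Funct. Anal. 9 (1999).

[V] W. Veech, *Unique ergodicity of horospherical flows*, Amer. J. Math. 99 (1977).
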